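\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Act}{\mathbb L}
\newcommand{\eps}{\varepsilon}
\newcommand{\hmin}{\underline h}

\newtheorem{teorema}{Theorem}[section]
\newtheorem{prop}[teorema]{Proposition}
\newtheorem{lemma}[teorema]{Lemma}
\newtheorem{cor}[teorema]{Corollary}
\newtheorem{definition}[teorema]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Convergence of the minimizers of Evans' functional]{Convergence of the minimizers\\ of Evans' functional and of the $p$-energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a smooth Tonelli Hamiltonian on a closed manifold $M$ of dimension at most $3$. If $u_k\in C^1(M)$ is the normalized minimizer of Evans' functional
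\[
\int_M e^{kH(x,d_xu)}\,dx,
\]
we prove that the whole family $u_k$ converges uniformly as $k\to+\infty$. The same holds for $p$-harmonic maps from $M$ to the circle as $p\to+\infty$. Hence each homotopy class contains, up to rotation, only one $\infty$-harmonic map in the sense of Daskalopoulos and Uhlenbeck. We characterize the limit by a recurrence property, and we show that convergence can fail for a $C^3$ metric in dimension $4$.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{exponential approximation} was proposed by Evans \cite{Ev} as a variational way of building the objects of weak KAM theory. Let $H:T^*M\to\R$ be a Tonelli Hamiltonian on a closed connected manifold $M$. Its critical value is
\[
c(H)=\inf_{u\ \text{Lipschitz}}\ \esssup_{x\in M}H(x,d_xu),
\]
and the functions attaining the infimum are the \emph{critical subsolutions}. Evans replaces the supremum by the integral
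\begin{equation}\label{eq evans}
\int_M e^{kH(x,d_xu)}\,dx .
\end{equation}
When $H\geq0$ one can also use
\begin{equation}\label{eq power}
\int_M H(x,d_xu)^k\,dx .
\end{equation}
The main example of \eqref{eq power} is $H(x,\xi)=|\omega_x+\xi|_g^2$, where $g$ is a Riemannian metric and $\omega$ is a smooth closed $1$-form. The functional is then the $p$-energy of $\omega+du$, with $p=2k$.

For $k\geq2$, each of these strictly convex functionals has a unique minimizer $u_k$ with mean zero. Every sequence $k\to+\infty$ has a subsequence along which $u_k$ converges uniformly to a critical subsolution. The question is whether the limit depends on the subsequence.

For the Dirichlet problem for the $p$-Laplacian, the corresponding question is answered by Jensen's uniqueness theorem \cite{Je} for the limit equation. On a closed manifold there is no such theorem. For instance, on $(\R/2\pi\Z)^2$ with the metric $dx^2+(2-\cos^2x)^{-1}dy^2$, the circle-valued maps $y$ and $y\pm\sin x$ are homotopic, have the same Lipschitz constant, and are smooth solutions of the $\infty$-Laplace equation. We show that in low dimension the approximation nevertheless makes a choice. Set $\hmin(x)=\min_\xi H(x,\xi)$.

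\begin{teorema}\label{teo main}
Let $H$ be a Tonelli Hamiltonian of class $C^2$. Suppose that $\dim M\leq2$, or that $\dim M=3$ and $\hmin$ is of class $C^4$. Let $u_k$ be the minimizers with mean zero of \eqref{eq evans}, or of \eqref{eq power}, and assume that they are of class $C^1$. Then $u_k$ converges uniformly, as $k\to+\infty$, to a critical subsolution $u_\infty$.
\end{teorema}

The regularity of $u_k$ is known in the two settings where the question arose. Under the hypotheses of \cite{Ev} (a smooth, uniformly convex Hamiltonian on the torus, with quadratic growth conditions) the minimizers of \eqref{eq evans} are smooth. The minimizers of the $p$-energy are of class $C^{1,\alpha}$, see \cite{To}. In the second setting $\hmin\equiv0$, and we obtain the following.

\begin{cor}\label{cor main}
Let $M$ be a closed connected manifold of dimension at most $3$, with a Riemannian metric of class $C^2$. In every homotopy class of maps $M\to S^1$, the $p$-harmonic maps, suitably rotated, converge uniformly as $p\to+\infty$.
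\end{cor}

The limit can be described without reference to the approximation. We call a Lipschitz function \emph{balanced} if it has the recurrence property of Definition \ref{def balanced} below.

\begin{prop}\label{prop charac}
The function $u_\infty$ of Theorem \ref{teo main} is the only balanced function with mean zero. In particular, up to an additive constant, it depends neither on the volume $dx$ nor on the choice between \eqref{eq evans} and \eqref{eq power}.
\end{prop}

The restrictions on the dimension and on $\hmin$ reflect a real obstruction, as the case $n=3$ of the next result shows.

\begin{teorema}\label{teo counter}
Let $n\geq3$.
\begin{itemize}
\item[\rm(i)] There are $P\in\R^n$ and $a\in C^{2n-3}(\T^n)$ such that, for $H(x,\xi)=|P+\xi|^2-a(x)$, the minimizers of \eqref{eq evans} do not converge.
\item[\rm(ii)] There are a metric of class $C^{2n-3}$ on $\T^{n+1}$ and a homotopy class of maps $\T^{n+1}\to S^1$ in which the $p$-harmonic maps do not converge modulo rotations.
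\end{itemize}
\end{teorema}

We do not settle the case of $C^\infty$ data in dimension $4$ or more.

The accumulation points of Evans' minimizers were studied by Yu \cite{Yu}, and the associated Mather measures in \cite{GISY}. Recently Tran and Yu \cite{TY} proved that, on tori of dimension at most $3$, every accumulation point is strict outside the Aubry set. Daskalopoulos and Uhlenbeck \cite{DU}, motivated by Thurston's theory of best Lipschitz maps, define an $\infty$-harmonic map to the circle as any accumulation point of the $p$-harmonic ones, and leave its uniqueness open. Corollary \ref{cor main} gives this uniqueness on all closed surfaces and $3$-manifolds. To our knowledge, convergence of the whole family was open in both problems already for surfaces.

Our argument shares its use of closed measures with that of Davini, Fathi, Iturriaga and Zavidovique \cite{DFIZ} for the vanishing discount limit. They compare the approximate solution with a competing subsolution, through the Fenchel inequality, along the optimal curves of the approximate problem. They then use the fact that the measures carried by these curves become closed. Here a closed measure is supplied by the Euler--Lagrange equation of $u_k$. However, its normalized limit only sees the energy $c(H)$, and a subsolution is not determined by what happens at that energy. We therefore use closedness before passing to the limit, on sets of exponentially small relative mass (\S\ref{sez minimizers}). The comparison then shows that many level sets of the difference of two accumulation points contain an extremal (\S\ref{sez difference}). A Sard type argument rules this out (\S\ref{sez convergence}).

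Some other ingredients have precedents. Balanced functions are a continuous analogue of the max-balanced graphs of \cite{SS}, and our ascending curves are modeled on those known for $\infty$-harmonic functions \cite{Cr}. The Sard type argument is inspired by the work of Mather \cite{Ma1} and of Fathi, Figalli and Rifford \cite{FFR} on the Mather quotient. In those papers all the curves have the same energy, whereas here the energy is only a semicontinuous function of the level. This is handled by a lemma proved in the appendix. The examples of \S\ref{sez examples}, like those of \cite{Ma2}, rest on Whitney's functions that are not constant on an arc of critical points.

\section{Preliminaries}\label{sez prelim}

Throughout, $M$ is a closed connected smooth manifold of dimension $n$. Norms and balls refer to an auxiliary Riemannian metric. The volume $dx$ is any measure with positive continuous density, normalized to have mass $1$. The letters $c,C$ denote positive constants that may change from line to line.

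A \emph{Tonelli Hamiltonian} is a $C^2$ function $H:T^*M\to\R$ which is superlinear in the fibers and has $\partial^2_\xi H$ positive definite. We refer to \cite{Fa} for the following facts. The Lagrangian $L(x,v)=\max_\xi\{\xi(v)-H(x,\xi)\}$ has the same properties, and $\hmin(x)=-L(x,0)$. For each $R>0$ there is $c_R>0$ such that the Fenchel inequality holds in the form
\begin{equation}\label{eq fenchel}
L(x,v)+H(x,\xi)-\xi(v)\geq c_R\,|\xi-\partial_vL(x,v)|^2\qquad\text{for }|v|,|\xi|\leq R .
\end{equation}
The left-hand side vanishes when $v=\partial_\xi H(x,\xi)$.

The action of an absolutely continuous curve is $\Act(\gamma)=\int L(\gamma,\dot\gamma)\,ds$. By Tonelli's theorem, a sequence of curves on a compact interval with bounded action has a subsequence converging uniformly to an absolutely continuous curve, and the action on every subinterval is lower semicontinuous along it. An \emph{extremal} is a $C^2$ solution of the Euler--Lagrange equation of $L$. A Lipschitz curve whose first variation vanishes is an extremal. The extremals on $[0,1]$ with a given bound on the speed form a compact set in the $C^1$ topology.

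The \emph{local energy} of a Lipschitz function $u:M\to\R$ is
\[
h_u(x)=\inf_{r>0}\ \esssup_{y\in B(x,r)}H(y,d_yu).
\]
This function is bounded and upper semicontinuous. We have $h_u\geq\hmin$ everywhere and $H(x,d_xu)\leq h_u(x)$ almost everywhere.

\begin{lemma}\label{lemma chain}
If $u$ is Lipschitz and $\gamma$ is absolutely continuous, then
\[
\frac{d}{ds}u(\gamma(s))\leq L(\gamma(s),\dot\gamma(s))+h_u(\gamma(s))\qquad\text{for a.e. }s.
\]
\end{lemma}

\begin{proof}
Let $s$ be a point where $\gamma$ and $u\circ\gamma$ are differentiable, and put $(x,v)=(\gamma(s),\dot\gamma(s))$. Fix $\eps>0$ and work in a chart. The Fenchel inequality gives $d_yu(v)\leq L(x,v)+h_u(x)+\eps$ for a.e.\ $y$ near $x$. By mollification, $u(x+\theta v)-u(x)\leq\theta\,(L(x,v)+h_u(x)+\eps)$ for small $\theta>0$. Since $u(\gamma(s+\theta))=u(x+\theta v)+o(\theta)$, the lemma follows.
\end{proof}

We will use two published results. The first is the superposition principle \cite[Theorem 8.2.1]{AGS}, applied after embedding $M$ in a Euclidean space.

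\begin{teorema}\label{teo superposition}
Let $X$ be a continuous vector field and $\sigma$ a finite measure on $M$, with $\int d\varphi(X)\,d\sigma=0$ for all $\varphi\in C^1(M)$. Then there is a finite measure $\Pi$ on $C([-1,1];M)$, concentrated on integral curves of $X$, whose image under $\gamma\mapsto\gamma(s)$ is $\sigma$ for every $s\in[-1,1]$.
\end{teorema}

The second is a standard bound for semialgebraic sets, see \cite[Chapter 4]{YC}.

\begin{teorema}\label{teo semialgebraic}
Let $B\subset\R^n$ be a closed ball of radius $\rho$ and $Q$ a polynomial of degree at most $m$. Then $B\cap\{Q\leq0\}$ has at most $C$ connected components, and any two points of a component are joined inside it by a curve of length at most $C\rho$. The constant $C$ depends only on $n$ and $m$.
\end{teorema}

\section{The minimizers and their accumulation points}\label{sez minimizers}

In this section and the next, the dimension is arbitrary. We write both functionals as $\int_M\Phi_k(H(x,d_xu))\,dx$, where $\Phi_k=\phi^k$, and $\phi(s)=e^s$ or $\phi(s)=s$. For $k\geq2$ the derivative $\Phi_k'$ is nonnegative, increasing and convex on $[\min H,+\infty)$. Moreover,
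\begin{equation}\label{eq separation}
\lim_{k\to+\infty}\frac{\Phi_k'(a)}{\Phi_k'(b)}=0\qquad\text{whenever }\min H\leq a<b .
\end{equation}
We first recall the usual compactness argument.

\begin{lemma}\label{lemma compact}
Every sequence $k\to+\infty$ has a subsequence along which $u_k$ converges to a critical subsolution, uniformly and weakly in every $W^{1,q}$, $q<\infty$.
\end{lemma}

\begin{proof}
By H\"older's inequality and minimality, for $k\geq q$ we have
\[
\|\phi(H(\cdot,du_k))\|_{L^q}\leq\|\phi(H(\cdot,du_k))\|_{L^k}\leq\phi(c(H)).
\]
Since $\phi(H(x,\xi))\geq|\xi|-C$, this bounds $u_k$ in $W^{1,q}$ and gives the subsequence. By convexity, the limit $u$ satisfies $\|\phi(H(\cdot,du))\|_{L^q}\leq\phi(c(H))$ for all $q$. Hence $H(x,d_xu)\leq c(H)$ almost everywhere.
\end{proof}

For the rest of this section, $u_k$ is of class $C^1$, and $k$ runs through a sequence along which $u_k\to u$ as in the lemma. Set
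\[
X_k(x)=\partial_\xi H(x,d_xu_k),\qquad \sigma_k=\Phi_k'(H(x,d_xu_k))\,dx .
\]
The Euler--Lagrange equation of $u_k$ reads
\begin{equation}\label{eq closed}
\int_M d\varphi(X_k)\,d\sigma_k=0\qquad\text{for every }\varphi\in C^1(M).
\end{equation}
In other words, the lift of $\sigma_k$ to $TM$ by $X_k$ is a closed measure. The local energy of $u$ bounds its mass from below.

\begin{lemma}\label{lemma mass}
Let $B$ be a ball centered at $x$, and let $\min H\leq b<h_u(x)$. There is $c>0$ such that $\sigma_k(B)\geq c\,\Phi_k'(b)$ for all large $k$.
\end{lemma}

\begin{proof}
The set $A=\{y\in B: H(y,d_yu)>b\}$ has measure $c>0$. By weak lower semicontinuity, the mean of $H(y,d_yu_k)$ over $A$ is at least $b$ for large $k$. Jensen's inequality gives $\sigma_k(A)\geq c\,\Phi_k'(b)$.
\end{proof}

\begin{definition}\label{def balanced}
Let $u:M\to\R$ be Lipschitz. An absolutely continuous curve $\gamma$ is \emph{$(u,\lambda)$-ascending} if
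\[
u(\gamma(s'))-u(\gamma(s))\geq\int_s^{s'}\big(L(\gamma,\dot\gamma)+\lambda\big)\qquad\text{for all }s<s'.
\]
The function $u$ is \emph{balanced} if, for every $x\in M$ and every continuous $w:M\to\R$, there is a $(u,h_u(x))$-ascending curve $\gamma:[0,\ell]\to M$, with $\ell\geq1$, such that
\[
w(\gamma(0))\geq w(x)\geq w(\gamma(\ell)).
\]
\end{definition}

The curve is not required to pass through $x$. Informally, the curves that ascend at energy $h_u(x)$ cannot all cross a given hypersurface through $x$ in the same direction.

\begin{teorema}\label{teo balanced}
Every accumulation point $u$ of the family $u_k$ is balanced.
\end{teorema}

\begin{proof}
Fix $x$ and $w$, and put $\lambda=h_u(x)$ and $t=w(x)$. If $\lambda=\hmin(x)$, the constant curve at $x$ is $(u,\lambda)$-ascending and we are done. So we may assume $\lambda>\min H$.

Take $\eps>0$ with $\lambda-2\eps>\min H$, and let $B=B(x,\eps)$. By \eqref{eq closed}, Theorem \ref{teo superposition} provides a measure $\Pi_k$ on integral curves of $X_k$ with all marginals equal to $\sigma_k$. Call a curve \emph{bad} if it spends a time larger than $\eps$ in $\{H(\cdot,du_k)<\lambda-2\eps\}$. Markov's inequality and Lemma \ref{lemma mass} give, for large $k$,
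\[
\Pi_k(\text{bad curves})\leq\frac2\eps\,\Phi_k'(\lambda-2\eps),\qquad
\Pi_k(\gamma(0)\in B)\geq c\,\Phi_k'(\lambda-\eps).
\]
By \eqref{eq separation}, we can fix $k=k(\eps)\geq1/\eps$ in our sequence so that the second mass is more than three times the first.

The set $\{\gamma(0)\in B\}$ is covered by
\begin{align*}
E_1&=\{\gamma(0)\in B,\ w(\gamma(1))\leq t\},\\
E_2&=\{\gamma(0)\in B,\ w(\gamma(-1))>t\},\\
E_3&=\{w(\gamma(-1))\leq t<w(\gamma(1))\}.
\end{align*}
The marginals at times $-1$ and $1$ give the same mass to $\{w>t\}$. Hence $E_3$ has the same mass as
\[
E_3'=\{w(\gamma(1))\leq t<w(\gamma(-1))\}.
\]
It follows that one of $E_1,E_2,E_3'$ contains an integral curve of $X_k$ that is not bad. Restrict it to $[0,1]$, $[-1,0]$ or $[-1,1]$, respectively, and translate time. We get a curve $\gamma_\eps:[0,\ell_\eps]\to M$, with $\ell_\eps\in\{1,2\}$, such that
\[
w(\gamma_\eps(0))\geq\inf_Bw,\qquad w(\gamma_\eps(\ell_\eps))\leq\sup_Bw .
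\]
The Fenchel inequality for $u_k$ is an equality along $\gamma_\eps$. Since the curve is not bad, for $s<s'$ we obtain
\begin{align*}
u_k(\gamma_\eps(s'))-u_k(\gamma_\eps(s))
&=\int_s^{s'}\big(L(\gamma_\eps,\dot\gamma_\eps)+H(\gamma_\eps,d_{\gamma_\eps}u_k)\big)\\
&\geq\int_s^{s'}\big(L(\gamma_\eps,\dot\gamma_\eps)+\lambda\big)-(4+\lambda-\min H)\,\eps .
\end{align*}
In particular, the actions of the $\gamma_\eps$ are bounded. Let $\eps\to0$ along a sequence on which $\ell_\eps$ is constant. Tonelli's theorem gives a limit curve with the required properties.
\end{proof}

\section{The difference of two balanced functions}\label{sez difference}

In this section and the next, $u$ and $\hat u$ are balanced, and we suppose that $w=u-\hat u$ is not constant. On the interval $J=(\min w,\max w)$ we define
\[
\Lambda(t)=\max_{w(x)=t}\ \max\{h_u(x),h_{\hat u}(x)\}.
\]
Since $M$ is compact, $\Lambda$ is bounded and upper semicontinuous. Given $K\geq0$ and $\tau>0$, we say that $t$ is \emph{$(K,\tau)$-dominant} if $[t-\tau,t+\tau]\subset J$ and
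\begin{equation}\label{eq dominant}
\Lambda(t')\leq\Lambda(t)+K|t'-t|\qquad\text{for }|t'-t|\leq\tau .
\end{equation}
We now compare one of the two functions with the other along its ascending curves.

\begin{prop}\label{prop level curve}
If $t$ is $(K,\tau)$-dominant, there is an absolutely continuous curve $\gamma:[0,1]\to\{w=t\}$ such that
\begin{equation}\label{eq calibrated}
\frac d{ds}u(\gamma)=\frac d{ds}\hat u(\gamma)=L(\gamma,\dot\gamma)+\Lambda(t)\qquad\text{a.e.}
\end{equation}
Its speed is bounded by a constant independent of $t$, $K$ and $\tau$.
\end{prop}

\begin{proof}
Exchanging $u$ and $\hat u$ changes $w$ into $-w$ and $t$ into $-t$. We may thus assume that $h_u(x)=\Lambda(t)$ at some point $x$ with $w(x)=t$. Let $\gamma:[0,\ell]\to M$ be given by Definition \ref{def balanced}, and put $z=w\circ\gamma-t$. Then $z(0)\geq0\geq z(\ell)$. By Lemma \ref{lemma chain} applied to $\hat u$, and by \eqref{eq dominant},
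\[
\dot z\geq\Lambda(t)-h_{\hat u}(\gamma)\geq-K|z|\qquad\text{a.e.\ on }\{|z|\leq\tau\}.
\]
By Gronwall's lemma, if $z$ is positive at some time then it is positive at all later times. Likewise, if it is negative at some time then it is negative at all earlier times. Both cases are excluded, so $z\equiv0$. In particular $h_u(\gamma)\leq\Lambda(t)$. As $\gamma$ is $(u,\Lambda(t))$-ascending, Lemma \ref{lemma chain} applied to $u$ gives \eqref{eq calibrated}.

Finally, \eqref{eq calibrated} implies $L(\gamma,\dot\gamma)+\min H\leq\operatorname{Lip}(u)\,|\dot\gamma|$. This bounds the speed, because $L$ is superlinear.
\end{proof}

The next lemma controls $w$ near $\gamma$.

\begin{lemma}\label{lemma stability}
Let $t$ and $\gamma$ be as in Proposition \ref{prop level curve}, and let $[a,b]\subset[0,1]$ satisfy $K(b-a)\leq1/2$. Let $\eta:[a,b]\to\{|w-t|\leq\tau\}$ be a Lipschitz curve with the same endpoints as $\gamma|_{[a,b]}$. Set
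\[
\Delta=L(\eta,\dot\eta)+\Lambda(t)+K|w(\eta)-t|-\frac d{ds}u(\eta),
\]
and define $\hat\Delta$ in the same way with $\hat u$. Then $\Delta,\hat\Delta\geq0$ a.e., and
\begin{equation}\label{eq stability}
\max_{[a,b]}|w(\eta)-t|\leq\int_a^b\Delta=\int_a^b\hat\Delta\leq2\big(\Act(\eta)-\Act(\gamma|_{[a,b]})\big).
\end{equation}
In particular, $\gamma$ is an extremal.
\end{lemma}

\begin{proof}
The signs follow from Lemma \ref{lemma chain} and \eqref{eq dominant}. By \eqref{eq calibrated}, both integrals are equal to
\[
S=\Act(\eta)-\Act(\gamma|_{[a,b]})+K\int_a^b|w(\eta)-t| .
\]
Since $w(\eta(s))-t=\int_a^s(\hat\Delta-\Delta)$, we have $|w(\eta)-t|\leq S$. Therefore $S\leq\Act(\eta)-\Act(\gamma|_{[a,b]})+S/2$, which proves \eqref{eq stability}. It follows that, on short intervals, $\gamma$ minimizes the action among uniformly close Lipschitz curves with the same endpoints. Its first variation thus vanishes.
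\end{proof}

\section{Convergence of the minimizers}\label{sez convergence}

We keep the notation of \S\ref{sez difference}. Let $T$ be the set of $t\in J$ for which there is a point $x_t\in M$ with
\begin{equation}\label{eq rest}
w(x_t)=t,\qquad \hmin(x_t)=\Lambda(t),\qquad d_{x_t}\hmin=0 .
\end{equation}
We will reach a contradiction by showing that $T$ has both full measure and zero measure in $J$.

\begin{prop}\label{prop full}
If $n\leq3$, almost every $t\in J$ belongs to $T$.
\end{prop}

\begin{proof}
Let $\nu$ be the image of $dx$ under $w$. For each integer $m\geq1$, let $\nu_m$ be the image of the restriction of $dx$ to $\{0<|dw|<1/m\}$. The distribution functions of these measures have finite derivatives $\nu'(t)$ and $\nu_m'(t)$ at almost every $t$. The sequence $\nu_m'$ is nonincreasing and $\int\nu_m'\,dt\leq\nu_m(\R)\to0$. Hence $\nu_m'(t)\to0$ for almost every $t$.

Fix $t\in J$ at which these properties and the conclusion of Lemma \ref{lemma dominant} hold. That lemma provides $K\geq0$, numbers $\tau_j\to0$, and $(K,\tau_j)$-dominant points $t_j$ with
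\[
|t_j-t|\leq\tau_j,\qquad\Lambda(t_j)\to\Lambda(t).
\]
Let $\gamma_j$ be the extremal associated with $t_j$ in \S\ref{sez difference}. After extraction, $\gamma_j$ converges in $C^1$ to an extremal $\gamma$ contained in $\{w=t\}$.

Suppose that $\gamma$ is constant, equal to $x_t$. Passing to the limit in the integrated form of \eqref{eq calibrated} gives $L(x_t,0)+\Lambda(t)=0$. The Euler--Lagrange equation gives $\partial_xL(x_t,0)=0$. Thus $t\in T$. We now assume that $\gamma$ is not constant and derive a contradiction. Constants may depend on $t$, but not on $j$, and $j$ is taken large.

\smallskip
\emph{Step 1: a tube around $\gamma_j$.} Choose an interval $[a,b]$ with $K(b-a)\leq1/2$, and a chart around $\gamma([a,b])$, such that the first component of $\dot\gamma_j$ is at least $c>0$ on $[a,b]$. Let $I$ be the middle third of $[a,b]$, and let $\chi\in C_c^\infty((a,b))$ be equal to $1$ on $I$. For small $y\in\R^n$ put $\eta_y=\gamma_j+\chi y$. Since $\gamma_j$ is an extremal of bounded speed and $L$ is $C^2$, there is $A>0$ with
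\[
\Act(\eta_y)-\Act(\gamma_j|_{[a,b]})\leq A|y|^2 .
\]
Define $r_j$ by $4Ar_j^2=\tau_j$. The continuous function $y\mapsto\max|w(\eta_y)-t_j|$ vanishes at $0$. By Lemma \ref{lemma stability}, it takes no value in $(\tau_j/2,\tau_j]$ on the ball $\{|y|\leq r_j\}$. It is therefore at most $\tau_j/2$ on this ball, and the lemma applies to all these curves. In particular,
\begin{equation}\label{eq quadratic}
|w(\gamma_j(s)+y)-t_j|\leq2A|y|^2\qquad\text{for }s\in I,\ |y|\leq r_j .
\end{equation}

Let $\mu_j$ be the law of $\gamma_j(s)+y$, where $(s,y)$ is uniformly distributed in $I\times\{|y|\leq r_j\}$. By \eqref{eq quadratic}, it is carried by $\{|w-t|\leq2\tau_j\}$. The curve $\gamma_j|_I$ spends a time at most $Cr_j$ in any ball of radius $r_j$. Consequently
\begin{equation}\label{eq density}
\mu_j\leq Cr_j^{1-n}\,dx\leq\frac C{\tau_j}\,dx .
\end{equation}
This is where we use $n\leq3$.

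\smallskip
\emph{Step 2: the gradient of $w$ in the tube.} For almost every $(s,y)$, the function $u$ is differentiable at $x=\gamma_j(s)+y$, and
\[
H(x,d_xu)\leq h_u(x)\leq\Lambda(t_j)+K|w(x)-t_j| .
\]
By \eqref{eq fenchel}, the function $\Delta$ associated with $\eta_y$ then satisfies
\[
\Delta(s)\geq c\,|d_xu-\partial_vL(x,\dot\gamma_j(s))|^2 .
\]
The same holds for $\hat u$, so that $|d_xw|^2\leq C(\Delta(s)+\hat\Delta(s))$. Integrating and using \eqref{eq stability}, we find
\begin{equation}\label{eq L2}
\int|dw|^2\,d\mu_j\leq Cr_j^2 .
\end{equation}
For every $m$, \eqref{eq L2} and \eqref{eq density} yield
\[
\mu_j(dw\neq0)\leq Cm^2r_j^2+\frac C{\tau_j}\,\nu_m([t-2\tau_j,t+2\tau_j]).
\]
Letting $j\to\infty$ and then $m\to\infty$, we see that $\mu_j(dw\neq0)\to0$. By \eqref{eq L2} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq L1}
\int|dw|\,d\mu_j=o(r_j).
\end{equation}

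\smallskip
\emph{Step 3: concentration of $\nu$.} Let $0<\eps<1$. Apply \eqref{eq quadratic} at $\eps y$ and integrate along the radius. For almost every $(s,y)$, this gives
\[
|w(\gamma_j(s)+y)-t_j|\leq2A\eps^2r_j^2+Cr_j\int_\eps^1|dw|(\gamma_j(s)+\theta y)\,d\theta .
\]
The law of $\gamma_j(s)+\theta y$ is at most $\theta^{-n}\mu_j$. Hence
\[
\int|w-t_j|\,d\mu_j\leq2A\eps^2r_j^2+Cr_j\eps^{-n}\int|dw|\,d\mu_j .
\]
Since $\eps$ is arbitrary, \eqref{eq L1} shows that $\int|w-t_j|\,d\mu_j=o(\tau_j)$. Using \eqref{eq density} once more, we obtain for every $\eps>0$
\[
1=\lim_j\mu_j(|w-t_j|\leq\eps\tau_j)
\leq C\lim_j\frac{\nu([t_j-\eps\tau_j,t_j+\eps\tau_j])}{\tau_j}=2C\eps\,\nu'(t).
\]
The last equality holds because the distribution function of $\nu$ is differentiable at $t$ and $|t_j-t|\leq\tau_j$. As $C$ does not depend on $\eps$, this is a contradiction.
\end{proof}

\begin{prop}\label{prop null}
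If $\hmin$ is of class $C^r$ with $r=\max\{2,2n-2\}$, then $T$ has measure zero.
\end{prop}

\begin{proof}
For $\lambda\in\R$, let $f_\lambda(x)$ be the Lebesgue measure of
\[
\{t\in J:\ t\leq w(x),\ \Lambda(t)\leq\lambda\}.
\]
This is a Lipschitz function of $w(x)$. Recall that $dw=0$ a.e.\ on the preimage under $w$ of a null set. The chain rule therefore shows that, at almost every $x$, either $d_xf_\lambda=0$, or $d_xf_\lambda=d_xw$ and $\Lambda(w(x))\leq\lambda$. In the second case we may assume that $H(x,d_xu)$ and $H(x,d_x\hat u)$ are at most $\lambda$. Inequality \eqref{eq fenchel} with $v=0$ now gives
\begin{equation}\label{eq sqrt}
|d_xf_\lambda|\leq C\sqrt{(\lambda-\hmin(x))^+}\qquad\text{a.e.,}
\end{equation}
with $C$ independent of $\lambda$. The right-hand side is continuous, so this bound can be integrated along every rectifiable curve.

Using a fixed finite atlas, cover $M$ by $C\rho^{-n}$ closed coordinate balls $B$ of radius $\rho$. Let $Q$ be the Taylor polynomial of order $r$ of $\hmin$ at the center of $B$. On $B$ we have
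\[
|\hmin-Q|\leq\eps\rho^r,\qquad|d\hmin-dQ|\leq\eps\rho^{r-1},
\]
where the norm is the Euclidean one, and $\eps=\eps(\rho)\to0$ uniformly in $B$. The critical points of $\hmin$ in $B$ lie in $B\cap\{|dQ|^2\leq\eps^2\rho^{2r-2}\}$. Let $Z$ be a connected component of this set, and put $\lambda=\max_Z\hmin$.

By Theorem \ref{teo semialgebraic}, the oscillation of $Q$ on $Z$, and hence that of $\hmin$, is at most $C\eps\rho^r$. By the same theorem and \eqref{eq sqrt}, the oscillation of $f_\lambda$ on $Z$ is at most $C\sqrt\eps\,\rho^{1+r/2}$. As $w(Z)$ is an interval, this last oscillation is the measure of $w(Z)\cap\{t\in J:\Lambda(t)\leq\lambda\}$. By \eqref{eq rest}, that set contains every $t\in T$ with $x_t\in Z$.

There are at most $C\rho^{-n}$ components in all. The outer measure of $T$ is thus at most $C\sqrt\eps\,\rho^{1+r/2-n}$, which tends to $0$ with $\rho$.
\end{proof}

We can now conclude.

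\begin{proof}[Proof of Theorem \ref{teo main} and Proposition \ref{prop charac}]
The function $\hmin=-L(\cdot,0)$ is always of class $C^2$, and it is $C^4$ by assumption if $n=3$. If two balanced functions had a nonconstant difference, Propositions \ref{prop full} and \ref{prop null} would both apply and would contradict each other. Hence there is at most one balanced function with mean zero. By Lemma \ref{lemma compact} and Theorem \ref{teo balanced}, such a function exists, it is a critical subsolution, and it is the only accumulation point of $u_k$. Finally, Definition \ref{def balanced} involves neither $\Phi_k$ nor the density of $dx$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor main}]
Take a smooth map $f:M\to\R/\Z$ in the class, and let $H(x,\xi)=|d_xf+\xi|^2_g$. Up to rotation, the $p$-harmonic map homotopic to $f$ is $f+u_{p/2}$, where $u_k$ minimizes \eqref{eq power} for the Riemannian volume. It is of class $C^1$, and $\hmin\equiv0$. Theorem \ref{teo main} applies.
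\end{proof}

\section{Examples of divergence}\label{sez examples}

In this section we prove Theorem \ref{teo counter}. The function $a$ will vanish on a fractal arc along which the limit has to increase by a fixed amount. At alternate scales, it will be cheaper to place the whole increase on one or the other of two disjoint parts of the arc.

Fix $D\in(n-\frac12,n)$ and set $q=2D-2>2n-3$. Since $1<D<n$, by \cite[\S4]{As} there is an arc $\gamma:[0,1]\to\R^n$ with
\begin{equation}\label{eq snowflake}
c\,|s-s'|^{1/D}\leq|\gamma(s)-\gamma(s')|\leq C\,|s-s'|^{1/D}.
\end{equation}
We pass to a subarc and apply a similarity, so that its image $\Gamma$ lies in $(\frac14,\frac34)^n$ and its first coordinate satisfies
\[
\alpha:=\gamma^1(0)<\gamma^1(s)<\gamma^1(1)=:\beta\qquad\text{for }0<s<1 .
\]
In $\T^n=\R^n/\Z^n$, let $\Omega=\{\alpha<x_1<\beta\}$ and $F=\Gamma\cup(\T^n\setminus\Omega)$. Let $\delta$ be a regularized distance to $F$, see \cite[Chapter VI]{St}. It is comparable to $\dist(\cdot,F)$, it is smooth outside $F$, and its derivatives of order $m$ are $O(\delta^{1-m})$.

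Put $I_1=[\frac15,\frac25]$ and $I_2=[\frac35,\frac45]$. Choose $\chi_1,\chi_2\in C^\infty_c(\Omega;[0,1])$ with disjoint supports, such that $\chi_i=1$ on a neighborhood $U_i$ of $\gamma(I_i)$.

\begin{lemma}\label{lemma whitney}
For $i=1,2$ there is a continuous closed $1$-form $\omega_i$ on $\T^n$, cohomologous to $dx_1$, such that $|\omega_i|^2\leq C\delta^q$. Moreover, for some $\delta_0>0$, it vanishes on $\{\delta\leq\delta_0\}\setminus U_i$.
\end{lemma}

\begin{proof}
In $\R\times\T^{n-1}$, let $\tilde F=\{x_1\leq\alpha\}\cup\Gamma\cup\{x_1\geq\beta\}$. Define $f_i=0$ on the first of these three sets and $f_i=1$ on the last. On $\Gamma$, let $f_i\circ\gamma$ be continuous, equal to $0$ to the left of $I_i$, equal to $1$ to its right, and affine on $I_i$. By \eqref{eq snowflake}, $|f_i(x)-f_i(y)|\leq C|x-y|^D$ on $\tilde F$. Also, $f_i$ is locally constant on $\tilde F\setminus\gamma(I_i)$.

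Extend $f_i$ by Whitney's partition of unity \cite[Chapter VI]{St}. At a point $x\notin\tilde F$, the gradient of the extension is bounded by $C/\delta(x)$ times the oscillation of $f_i$ on $\tilde F\cap B(x,C\delta(x))$. Hence $f_i$ is $C^1$, and $df_i$ vanishes on $\tilde F$ and has the two stated properties in $\Omega$. It thus defines the required form on $\T^n$.
\end{proof}

Let $\theta\in C^\infty_c((\frac12,2);[0,1])$ be equal to $1$ near $1$. Define
\[
b_i(s)=\sum_{\substack{j\geq1\\ j\equiv i\bmod 2}}j\,\theta\Big(4^{-j}\log\frac1s\Big),\qquad
a=\delta^q\big(1+\chi_1b_1(\delta)+\chi_2b_2(\delta)\big),
\]
with $a=0$ on $F$. Terms with different indices $j$ have disjoint supports. Hence the derivatives of order $m$ of $a$ are $O(\delta^{q-m}(1+|\log\delta|))$, and $a\in C^{2n-3}(\T^n)$. Replacing $\delta$ from the start by a small multiple of it, we may assume $a\leq1/2$. Choose an integer $N$ so large that $\eps=1/N$ satisfies $|\eps\omega_i|^2\leq\delta^q/2\leq a/2$, and let $P=\eps\,dx_1$.

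\begin{proof}[Proof of Theorem \ref{teo counter}]
For (i) we use $P$ and $a$. For (ii) we use the metric $|dx|^2+(1-a(x))^{-1}dy^2$ on $\T^n\times\T$ and the closed form $P+dy$. Its multiple $N(P+dy)$ has integer periods, and multiplication by $N$ does not affect convergence. By uniqueness, the minimizers do not depend on $y$. In both cases, therefore, $u_k$ minimizes $\int_{\T^n}G_k(x,|P+d_xu|^2)\,dx$, where
\[
G_k(x,z)=e^{k(z-a)}\qquad\text{or}\qquad G_k(x,z)=(1-a)^{-1/2}(1+z-a)^k .
\]
In both cases the excess $E_k(x,z)=G_k(x,z)-G_k(x,0)$ satisfies
\begin{equation}\label{eq excess}
E_k(x,z)\geq kz\,e^{-2ka}\quad\text{for }z\geq0,\qquad
E_k(x,z)\leq2e^{-ka/2}\quad\text{for }0\leq z\leq a/2 .
\end{equation}

Suppose that $u_k\to u$ uniformly. Fix $i\in\{1,2\}$, let $j\to\infty$ with $j\equiv i\bmod2$, and set $\rho=\exp(-4^j)$ and $k=\lceil\rho^{-q}\rceil$. Comparing $P+du_k$ with $\eps\omega_i$ and using \eqref{eq excess}, we get
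\begin{equation}\label{eq comparison}
k\int_{\T^n}|P+du_k|^2e^{-2ka}\,dx\leq2e^{-k\delta_0^q/2}+2\int_{U_i}e^{-ka/2}\,dx .
\end{equation}

We claim that the right-hand side is $o(\rho^{n-D})$. By \eqref{eq snowflake}, the set $U_i\cap\{\delta\leq s\}$ has measure at most $Cs^{n-D}$. Fix $R>1$. For large $j$ we have $b_i=j$ on $[\rho/R,R\rho]$. Split $U_i$ according to whether $\delta$ is below, in, or above this interval. This gives
\[
\rho^{D-n}\int_{U_i}e^{-ka/2}\,dx\leq C\Big(R^{D-n}+R^{n-D}e^{-jR^{-q}/2}+\sum_{m\geq0}(2^mR)^{n-D}e^{-(2^mR)^q/2}\Big).
\]
The claim follows by letting $j\to\infty$ and then $R\to\infty$.

On $\R^n$, write $\tilde u_k=\eps x_1+u_k$ and $\tilde u=\eps x_1+u$. Since $a=0$ outside $\Omega$, \eqref{eq comparison} shows that $\tilde u$ is constant on $\{\beta\leq x_1\leq\alpha+1\}$. Hence
\begin{equation}\label{eq increment}
\tilde u(\gamma(1))=\tilde u(\gamma(0))+\eps .
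\end{equation}

Now let $\gamma([s,s'])$ be a subarc that does not meet $\supp\chi_i$. Divide $[s,s']$ into $\lceil\rho^{-D}\rceil$ equal parts, and let $B_0,B_1,\dots$ be the balls of radius $C_1\rho$ centered at the images of the division points. By \eqref{eq snowflake}, we can fix $C_1$ so that $B_{m+1}\subset2B_m$, and the doubled balls $2B_m$ have overlap bounded independently of $j$. Let $W$ be their union.

For large $j$, on $W$ we have $\chi_i=0$ and $\delta\leq C\rho$. The function $b_{3-i}$ vanishes on $[\rho^2,C\rho]$, while $a\leq C\delta^q\log(1/\delta)\leq C\rho^q$ where $\delta\leq\rho^2$. Thus $ka\leq C$ on $W$, and \eqref{eq comparison} yields
\[
\int_W|d\tilde u_k|^2\,dx=o(\rho^{n-D+q})=o(\rho^{n+D-2}).
\]
By the Poincar\'e inequality, the means of $\tilde u_k$ on $B_m$ and $B_{m+1}$ differ by at most $C\rho^{1-n/2}\|d\tilde u_k\|_{L^2(2B_m)}$. By the Cauchy--Schwarz inequality, the means on the first and last balls differ by at most
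\[
C\rho^{1-n/2-D/2}\,\|d\tilde u_k\|_{L^2(W)}=o(1).
\]
Therefore $\tilde u(\gamma(s))=\tilde u(\gamma(s'))$.

We have shown that $\tilde u\circ\gamma$ is locally constant outside $\gamma^{-1}(\supp\chi_i)$, for $i=1$ and for $i=2$. The two supports are disjoint, so $\tilde u\circ\gamma$ is constant. This contradicts \eqref{eq increment}.
\end{proof}

\appendix

\section{Dominant points of a semicontinuous function}

In this appendix, $\Lambda$ is any real-valued upper semicontinuous function on an open interval $J$. Dominant points are defined by \eqref{eq dominant}.

\begin{lemma}\label{lemma dominant}
For almost every $t\in J$ there are $K\geq0$, positive numbers $\tau_j\to0$, and $(K,\tau_j)$-dominant points $t_j$ with $|t_j-t|\leq\tau_j$. For any such sequence, $\Lambda(t_j)\to\Lambda(t)$.
\end{lemma}

\begin{proof}
The last assertion follows from $\Lambda(t)\leq\Lambda(t_j)+K\tau_j$ and upper semicontinuity.

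Let $S$ be the set where the first assertion fails. For each $t\in S$ there is $r>0$ such that no point $s$ with $0<|s-t|<r$ is $(0,|s-t|)$-dominant. Hence $S$ is a countable union of sets $S'$, on each of which a single $r$, larger than the diameter of $S'$, has this property.

Let $t<t'$ be two points of such a set $S'$. The maximum of $\Lambda$ on $[t,t']$ cannot be attained at an interior point $s$, because $s$ would then be $(0,\min\{s-t,t'-s\})$-dominant. So it equals $\max\{\Lambda(t),\Lambda(t')\}$. Now all points $t\in S'$, with at most one exception, satisfy $\Lambda(t)\geq\Lambda(t')$ for some other $t'\in S'$. Each such $t$ therefore maximizes $\Lambda$ on an interval $[q,t]$ or $[t,q]$, with $q\in J$ rational and $q\neq t$.

Consider the first case. The function $\Lambda_q(s)=\max_{[q,s]}\Lambda$ is nondecreasing and lies above $\Lambda$, with equality at $t$. If it had a finite derivative at $t$, then $t$ would be $(K,\tau)$-dominant for some $K$ and all small $\tau$. We could then take $t_j=t$, contrary to $t\in S$. By Lebesgue's theorem on monotone functions, $t$ lies in a null set depending only on $q$. The second case is symmetric. Since there are countably many $q$ and $S'$, the set $S$ has measure zero.
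\end{proof}

\end{document}
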